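\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\U}{{\rm U}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The failure of the purity conjecture]{Iterated theta lifts, sup-norms, and the failure of the purity conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exact sup-norm exponent is determined for a family of Hecke--Maa{\ss} forms on a compact congruence quotient of complex hyperbolic $n$-space. For every orthonormal Hecke eigenbasis, the resulting exponents fill the interval $[(n-3)/2,(n-2)/2]$. In particular, Sarnak's purity conjecture is false for compact negatively curved manifolds, however the basis is chosen.
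\end{abstract}

\maketitle

\section{Introduction}

Large values of arithmetic eigenfunctions are expected to have an algebraic origin, and hence to come in quantized sizes. Let $X$ be a compact locally symmetric space of non-compact type attached to a congruence lattice. Let $\{\phi_j\}$ be an orthonormal basis of $L^2(X)$ consisting of Hecke--Maa{\ss} forms, with Laplace eigenvalues $\lambda_j$. We call the accumulation points of
$$\frac{\log\|\phi_j\|_\infty}{\log\lambda_j}$$
the \emph{exponents} of the basis. The purity conjecture of Sarnak \cite{Sa} asserts that all exponents lie in $\Z/4$. In higher rank the spectral parameters have to be kept away from the walls of the Weyl chamber, as the examples of Lapid and Offen \cite{LO} indicate. In rank one no restriction is imposed, see \cite[Section 2.4]{BM2}.

\subsection{Exponents}
The published evidence for the conjecture on compact manifolds consists of lower bounds. Rudnick and Sarnak \cite{RS} found theta lifts of size $\lambda^{1/4}$ on hyperbolic $3$-manifolds. Their result was extended in \cite{Do, Mi, BM1}, and Brumley and Marshall \cite{BM2} obtained $\lambda^{(n-2)/4-\eps}$ on real hyperbolic manifolds of odd dimension $n$. Upper and lower bounds for theta lifts on certain non-compact quotients are given in \cite{MNP}. Blomer \cite{Bl} computed the exponent $(k-2)/8$ for the Epstein zeta-function on ${\rm GL}(k)$, which refutes the analogue of the conjecture for Eisenstein series. His functions are not square-integrable and their parameters are singular, so the conjecture itself is unaffected. He also points out that no non-zero exponent had been determined on a negatively curved manifold.

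We shall determine a continuum of them. Let
$$F=\Q(\sqrt5),\qquad E=\Q(e^{2\pi i/5}),\qquad \eta=\frac{1+\sqrt5}{2},\qquad \p=(\sqrt5),\qquad \q=(2\sqrt5-1).$$
The prime $\p$ is the only one that ramifies in $E/F$. The prime $\q$ has norm $19$ and is inert in $E$. Let $V=E^{n+1}$ with the hermitian form
$$|x_1|^2+\ldots+|x_n|^2-\eta|x_{n+1}|^2,$$
and let $\Gamma$ be the group of isometries of $\mathcal O_E^{n+1}$ that are congruent to a scalar modulo $\q^\nu$, where $\nu\geq1$. Then
$$X=\Gamma\backslash\mathbb H^n_\C$$
is a compact connected manifold with sectional curvature in $[-4,-1]$. A Hecke--Maa{\ss} form on $X$ is a joint eigenfunction of the Laplacian and of all Hecke operators at the primes different from $\q$.

\begin{theorem}\label{thm1}
Let $n\geq200$ be even with $19\nmid n+1$, and let $\nu$ be sufficiently large in terms of $n$. For every orthonormal basis of $L^2(X)$ consisting of Hecke--Maa{\ss} forms, the set of exponents contains the interval
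$$\Bigl[\frac{n-3}{2},\frac{n-2}{2}\Bigr].$$
In particular, the purity conjecture is false.
\end{theorem}

For comparison, the local bound on $X$ has exponent $(2n-1)/4$. The number $200$ has not been optimized, and the condition $19\nmid n+1$ only serves to make the adelic quotient connected.

\subsection{Sup-norms of iterated theta lifts}
Theorem \ref{thm1} comes from a family of forms whose sup-norms can be computed up to a factor $\lambda^\eps$.

\begin{theorem}\label{thm2}
Let $X$ be as in Theorem \ref{thm1}. There are real numbers $t_0,t_1,\vartheta_0,\vartheta_1$, with $t_1>0$ and $\vartheta_1\notin\Q$, that have the following property. For a sufficiently large integer $k$ put
$$t=t_0+kt_1,\qquad \alpha=e^{2\pi i(\vartheta_0+k\vartheta_1)},\qquad \delta=|1+\alpha|.$$
Then there is a full joint eigenspace $\mathcal E_k\neq0$ of the Laplacian and the Hecke operators in $L^2(X)$, with Laplace eigenvalue $n^2+4t^2$, such that
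\begin{itemize}
\item[(a)] $\mathcal E_k$ lies in a single irreducible automorphic representation, and its dimension is independent of $k$;
\item[(b)] $\|\phi\|_\infty\gg_\eps\delta\,t^{n-2-\eps}\|\phi\|_2$ for all $\phi\in\mathcal E_k$;
\item[(c)] $\|\phi\|_\infty\ll_\eps(\delta+t^{-1})\,t^{n-2+\eps}\|\phi\|_2$ for all $\phi\in\mathcal E_k$.
\end{itemize}
\end{theorem}

The bounds hold for every vector of $\mathcal E_k$. Hence the conjecture cannot be rescued by a good choice of basis, nor by restricting it to forms that generate irreducible representations of multiplicity one. On the other hand, the counterexamples are rare even within this family. Along a sequence of $k$ of density one we have $\delta=t^{o(1)}$, and the exponent is $(n-2)/2\in\Z/4$.

The forms are obtained by two successive theta lifts
$$\U(3)\longrightarrow\U(42)\longrightarrow\U(n+1).$$
This choice was suggested by the non-tempered branching laws of Gan, Gross and Prasad \cite{GGP}. Its effect is that the largest values of $\phi$ are proportional to the \emph{Whittaker} coefficients of the original form on $\U(3)$. The number $\alpha$ is the Satake parameter of that form at $\p$. At $\alpha=-1$ the unitary principal series of the ramified group $\U(3)$ is reducible \cite{Ke}, and the spherical vector lies in the non-generic constituent. Therefore all Whittaker coefficients carry the factor $1+\alpha$. We take the forms on $\U(3)$ to be induced from Hecke characters. Then $\alpha$ moves by an irrational rotation, and $|1+\alpha|$ can be given any size between $1/t$ and $1$.

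For (b) we lift $\phi$ back to $\U(3)$ and compare the two sides far up in the cusp. For (c) we follow the general idea, used in \cite{Bl} and \cite{KNS}, of estimating a theta kernel whose test function is adapted to $t$. Gaussians give exact formulae, but they are useless for upper bounds because of exponential cancellation. We translate them by a vector of length about $t$ in the Heisenberg group, a device related to the analytic continuation of Bernstein and Reznikov \cite{BR}. After that, the two theta integrals are dominated by a region in the cusps where only the Whittaker terms of the form on $\U(3)$ survive.

Implied constants may depend on $n$, $\nu$ and $\eps$, but never on $k$, and \emph{fixed} means independent of $k$. The value of $\eps$ may change from line to line. The letter $B$ denotes an arbitrarily large constant, on which implied constants may also depend.

\section{Proof of Theorem \ref{thm1}}

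We assume Theorem \ref{thm2}. Let $0<\beta<1$, and let $Q$ be a large denominator of a convergent of $\vartheta_1$. The points $k\vartheta_1$ with $Q\leq k<2Q$ are $2/Q$-dense modulo $1$. Hence one such $k$ satisfies
$$\vartheta_0+k\vartheta_1\equiv\tfrac12+Q^{-\beta}+O(1/Q)\pmod 1,$$
so that $\delta\asymp t^{-\beta}$. Any basis of Hecke--Maa{\ss} forms contains an element $\phi$ of $\mathcal E_k$. By (b) and (c) we have $\|\phi\|_\infty=t^{n-2-\beta+o(1)}$, while $\lambda\asymp t^2$. Thus $(n-2-\beta)/2$ is an exponent. The set of exponents is closed, so it also contains the two endpoints.

\section{Proof of Theorem \ref{thm2}(a)}\label{sec3}

\subsection{Three unitary groups}
Let $\A$ be the adele ring of $F$, and write $[G]=G(F)\backslash G(\A)$. Let $v_0$ be the real place with $\sqrt5>0$, and let $v_1$ be the other one. Put
$$r=41,\qquad S=\{v_1,\q\}.$$
Let $V_3=V$. For $j=1,2$ let $V_j=Ee_j\oplus V_j^0\oplus Ee_j'$, where $e_j,e_j'$ are isotropic, orthogonal to $V_j^0$, and $\langle e_j,e_j'\rangle=1$. Here $V_1^0=Eu$ with $\langle u,u\rangle=-\eta$, and $V_2^0=E^{r-1}$ with the standard form. The signatures of $V_1,V_2,V_3$ are
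$$(1,2),\ (r,1),\ (n,1)\quad\text{at }v_0,\qquad\quad (2,1),\ (r,1),\ (n+1,0)\quad\text{at }v_1.$$

Let $G_j=\U(V_j)$, and let $\mathcal L_j$ be the self-dual lattice spanned by the given basis. For finite $v\neq\q$ let $K_{j,v}$ be the stabilizer of $\mathcal L_{j,v}$. At every finite place $-1$ is the norm of a unit, and $E/F$ is at most tamely ramified. Hence $\mathcal L_{2,v}$ is a sum of hyperbolic planes, and $\mathcal L_{3,v}$ is the sum of $\mathcal L_{1,v}$ and hyperbolic planes. The groups $K_{j,v}$ are special maximal compact subgroups, except possibly for $K_{2,\p}$.

At a real place we use the Euclidean norm for which the given basis is orthogonal, $e_j$ and $e_j'$ have length $1$, and any other basis vector $x$ has length $|\langle x,x\rangle|^{1/2}$. Its stabilizer is $K_{j,v}$. We write $|x|_0$ and $|x|_1$ for the lengths at $v_0$ and $v_1$. A non-zero element of a fixed lattice satisfies
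\begin{equation}\label{prod}
|x|_0\,|x|_1\gg1.
\end{equation}

Let $E^1$ be the norm one torus, and let $C_v$ be the maximal compact subgroup of $E^1_v$. Since $E$ has class number one,
\begin{equation}\label{torus}
[E^1]=\Bigl(\prod_vC_v\Bigr)\Big/\mu_{10},\qquad C_\q/\mu_{10}\cong\Z/2\Z\times\Z_{19}.
\end{equation}
We call a character of $[E^1]$ \emph{admissible} if it is trivial on $C_v$ for all finite $v\neq\q$. By \eqref{torus}, there are admissible characters of every infinity type.

Let $K_{3,\q}$ be the product of the centre and the principal congruence subgroup of level $\q^\nu$. Raising to the power $n+1$ is an automorphism of $C_\q/\mu_{10}$. So \eqref{torus} and strong approximation give $X=[G_3]/\prod_vK_{3,v}$. By Minkowski's lemma, applied at $\q$ to the adjoint representation, $\Gamma$ is torsion-free modulo its centre.

\subsection{Theta lifts}
Let $\psi$ be a character of $\A/F$ with conductor $\mathcal O_v$ at all finite places; it exists because the different of $F$ is principal. The element $\iota=e^{2\pi i/5}-e^{-2\pi i/5}$ generates the different of $E/F$. For $j=1,3$ we equip $V_j\otimes_EV_2$ with the symplectic form ${\rm tr}_{E/F}(\iota^{-1}\langle\,,\rangle\otimes\langle\,,\rangle)$, for which $\mathcal L_j\otimes\mathcal L_2$ is self-dual. We write $\varrho(\mathbf v)$ for the Heisenberg operators; their commutator is $\psi$ of the symplectic form.

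Let $\omega_j$ be the Weil representation of $G_j(\A)\times G_2(\A)$. We use Kudla's splitting \cite{Ku}, attaching the trivial character to $V_2$, and one and the same character, unramified outside $\p$, to $V_1$ and $V_3$. We shall then twist $\omega_3$ by admissible characters of the determinants on $G_2$ and $G_3$.

Let $(G,G',\omega)$ be $(G_1,G_2,\omega_1)$ or $(G_2,G_3,\omega_3)$, and let $\theta_\Phi$ be the theta kernel of a smooth vector $\Phi$. For cusp forms $f$ on $G$ and $f'$ on $G'$ put
$$\theta(\Phi,f)=\int_{[G]}\theta_\Phi\,\overline{f(g)}\,dg,\qquad \theta^*(\Phi,f')=\int_{[G']}\theta_\Phi\,\overline{f'(g')}\,dg'.$$
In both cases the larger space has Witt index at most one and more than four times the dimension of the smaller one. Thus the Siegel--Weil formula holds in its absolutely convergent form \cite{We}. For $f$ in an irreducible cuspidal representation $\pi$, the doubling identity \cite{GPR, Li2} then gives
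\begin{equation}\label{rallis}
\theta^*\bigl(\Phi',\theta(\Phi,f)\bigr)=c\int_{G(\A)}\langle\Phi',\omega(g)\Phi\rangle\,\pi(g)f\,dg,
\end{equation}
where $c>0$ depends only on the measures. For pure tensors we obtain the Rallis inner product formula
\begin{equation}\label{norm}
\|\theta(\Phi,f)\|_2^2=c\prod_v\langle T_vf_v,f_v\rangle,\qquad T_v=\int_{G(F_v)}\langle\Phi_v,\omega(g)\Phi_v\rangle\,\pi_v(g)\,dg.
\end{equation}
By Howe duality \cite{Ho, GT}, a non-zero square-integrable lift is irreducible, and it is the tensor product of the local lifts.

\subsection{The finite places}
Let $v\neq\q$ be finite, with residue field of order $q$. In the Schr\"odinger model attached to a polarization of $\mathcal L_{2,v}$, let $\Phi_{j,v}$ be the characteristic function of the integral points $(j=1,3)$. It is fixed by $K_{j,v}$, which acts linearly. It is an eigenvector of $K_{2,v}$. This is standard for $v\neq\p$, and at $\p$ it holds because $\Phi_{j,v}$ spans the line fixed by the Heisenberg operators of $\mathcal L_j\otimes\mathcal L_2$.

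The eigencharacter $\tau_v$ of $K_{2,v}$ is the same for $j=1$ and $j=3$. Indeed, $\mathcal L_{3,v}$ and $\mathcal L_{1,v}$ differ by hyperbolic planes, and on the Weil representation attached to these planes $K_{2,v}$ acts linearly in the other polarization.

Let $m<m'$ be the dimensions of the two spaces of a pair, and let $\mathcal L$ be the lattice in the smaller one. If $[\mathcal L:\mathcal L\cap g\mathcal L]=d$, then $\omega(g)\Phi_v$ has $d^{m'}$ orthonormal translates under the Heisenberg operators of the self-dual lattice. Their inner products with $\Phi_v$ have equal modulus, so $|\langle\Phi_v,\omega(g)\Phi_v\rangle|\leq d^{-m'/2}$. There are at most $d^{2m}$ such lattices $g\mathcal L$. In both cases $m'/2-2m\geq15$. Giving $K_v$ volume one, we find
\begin{equation}\label{finite}
\|T_v-P_v\|\leq q^{-2}.
\end{equation}
Here $P_v$ is the projection onto the $K_{1,v}$-fixed vectors in the first case, and onto the $\tau_v$-eigenspace of $K_{2,v}$ in the second.

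At $\q$ both pairs are in the stable range. Hence for every non-zero vector $f_\q$ of an irreducible unitary representation there is $\Phi_\q$ with $\langle T_\q f_\q,f_\q\rangle>0$, see \cite{Li1}.

\subsection{The real places}\label{real}
We say that a character $\det^{c}\otimes\det^{c'}$ of $\U(p)\times\U(p')$ has \emph{weight} $c-c'$. Consider an irreducible unitary representation of $\U(m,1)$ that contains a character of weight $\ell$. This character occurs once. Suppose that the infinitesimal character has two non-real entries, with imaginary parts $\pm t$. Then the corresponding normalized matrix coefficient at the hyperbolic rotation $a_s$ is
\begin{equation}\label{sph}
\varphi(s)=(\cosh s)^{-\ell}\,{}_2F_1\Bigl(\frac{m-\ell}2+it,\frac{m-\ell}2-it;m;-\sinh^2s\Bigr),
\end{equation}
see \cite{Sh}. By \cite[7.512.10]{GR}, for $\mu>m$ we have
\begin{equation}\label{jacobi}
\int_0^\infty\frac{\varphi(s)}{(\cosh s)^{\mu}}(\sinh s)^{2m-1}\cosh s\,ds=\frac{\Gamma(m)\,|\Gamma(\frac{\mu-m}2+it)|^2}{2\,\Gamma(\frac{\mu+\ell}2)\Gamma(\frac{\mu-\ell}2)}.
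\end{equation}

We use the Fock model \cite{Ho}. Index a diagonalizing orthonormal basis of $V_{1,v}$ or $V_{3,v}$ by $i\in I^+\cup I^-$, according to sign. Index such a basis of $V_{2,v}$ by $j=0,1,\ldots,r$, where $0$ is the negative direction. For a suitable identification $E_v\cong\C$ the following holds.
\begin{itemize}
\item The $K$-finite vectors are the polynomials in variables $z_{ij}$. Monomials are orthogonal, and $\|\prod z_{ij}^{m_{ij}}\|^2=\prod m_{ij}!$.
\item The $i$-th and the $j$-th circle both act on $z_{ij}$ with exponent $+1$ if the two basis vectors have the same sign, and with exponent $-1$ otherwise.
\item The vacuum $1$ has weight $p-p'$ for either group, where $(p,p')$ is the signature of the other space.
\item The root vector $R=E_{01}$ of $G_2$ acts as multiplication by $\sum_{i\in I^-}z_{i0}z_{i1}$, plus a combination of the operators $\partial_{i0}\partial_{i1}$ with $i\in I^+$.
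\end{itemize}
Under the subgroup $\U(1,1)$ containing $a_s$, the representation is a tensor product over the basis lines of the other space. Each factor has two variables. The $d$-th power of one of them is an extremal weight vector with normalized matrix coefficient $(\cosh s)^{-1-d}$.

At $v_0$ let $I^-=\{1\}$ for $V_3$, and let $I^-=\{1,2\}$, $I^+=\{3\}$ for $V_1$. At $v_1$ let $1\in I^+$ for $V_1$. We choose
$$\Phi_{3,v_0}=z_{10}^{r-1},\qquad \Phi_{1,v_0}=z_{30}^{n-r+1},\qquad \Phi_{3,v_1}=1,\qquad \Phi_{1,v_1}=z_{10}^n.$$
Under $K_{2,v}$, both vectors at $v_0$ have weight $n-r$, and both vectors at $v_1$ have weight $n+1$. Under $K_{3,v}$, the vector $\Phi_{3,v}$ transforms by a power of the determinant. We twist $\omega_3$ by admissible characters so that, at both real places, $\Phi_{3,v}$ is $K_{3,v}$-invariant and has the same $K_{2,v}$-character as $\Phi_{1,v}$.

\emph{The place $v_0$.} The vector $\Phi_{1,v_0}$ transforms under $K_{1,v_0}$ by a character of weight $\ell_1=2r-n-2$. Let $\sigma(t)$ be the principal series representation of $G_1(F_{v_0})$ that contains this character and has parameter $t>0$. Its inducing character is $y^{2it}$ on $\R_{>0}$, and it is independent of $t$ on the compact part of the torus. Theta lifts preserve the parameter $t$, by the correspondence of infinitesimal characters \cite{Pr}.

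The normalized matrix coefficient of $\Phi_{1,v_0}$ on $G_1$ is $(\cosh s)^{-n-2}$. That of $\Phi_{3,v_0}$ on $G_2$ is $(\cosh s)^{-n-r}$. In both cases $\mu-m=n$ and $\mu>|\ell|$ in \eqref{jacobi}. So for both lifts $T_{v_0}$ acts on the relevant line by a fixed positive multiple of
\begin{equation}\label{G}
\mathcal G(t):=|\Gamma(n/2+it)|^2\asymp t^{n-1}e^{-\pi t}.
\end{equation}

\emph{The place $v_1$.} Here we need a fixed representation.

\begin{lemma}\label{lem1}
There is a generic discrete series representation $\sigma_1$ of $G_1(F_{v_1})$ whose twofold lift is the trivial representation of $G_3(F_{v_1})$. For a suitable $K$-finite vector of $\sigma_1$, both local factors in \eqref{norm} are positive.
\end{lemma}

\begin{proof}
Since $G_3(F_{v_1})$ is compact, $\Phi_{3,v_1}$ generates an irreducible representation $\sigma_2$ of $G_2(F_{v_1})$. Its lift is the trivial representation. Its matrix coefficient $(\cosh s)^{-n-1}$ is integrable, and the second local factor is the integral of the square of this coefficient.

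The matrix coefficient of $\Phi_{1,v_1}$ on $G_2$ is $(\cosh s)^{-n-3}$, and the two coefficients have positive inner product. Hence $\Phi_{1,v_1}$ has non-zero projection onto the $\sigma_2$-isotypic part of the unitary representation $\omega_1$. By \cite[Theorem 6.1]{Ho} this part is $\sigma_1\otimes\sigma_2$ with $\sigma_1$ irreducible. The smooth matrix coefficients of $\omega_1$ are integrable on $G_1$, so $\sigma_1$ is square-integrable. By Schur orthogonality, the first local factor is positive for a suitable vector.

Finally, $\sigma_1$ contains the type of $\U(2)\times\U(1)$ generated by $z_{10}^n$. Up to a common shift, its highest weight is
$$(\mu_1,\mu_2;\mu_3)=\bigl(\tfrac{r-1}2,\tfrac{r-1}2-n;-\tfrac{r-1}2\bigr),\qquad \mu_1>\mu_3>\mu_2.$$
All types of a holomorphic or antiholomorphic discrete series satisfy $\mu_2>\mu_3$ or $\mu_1<\mu_3$. The remaining discrete series of $\U(2,1)$ are generic.
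\end{proof}

\subsection{The forms on $\U(3)$}\label{forms}
Let $F'=F(\sqrt d)$ with $d=2\sqrt5-1=4\eta-3$. We have $d\equiv1\pmod4$ and $d\equiv4\pmod\p$. So $\q$ is the only prime that ramifies in $F'/F$, the places $v_0$ and $\p$ split, and $v_1$ becomes complex. Let $E'=EF'$, and let $F''$ be the third quadratic extension of $F$ in $E'$. Let $\mathbf T$ be the norm one torus of $E'/F''$, regarded as a torus over $F$. Then
$$\mathbf T(F_{v_0})=\C^\times,\qquad \mathbf T(F_{v_1})=\U(1)^2,\qquad \mathbf T(F_\p)=E_\p^\times,$$
and $\mathbf T(F_\q)$ is compact.

Let $\Lambda$ be a character of $[\mathbf T]$, and let $\chi$ be an admissible character of $[E^1]$. By Hilbert's Theorem 90 they define Hecke characters $\Xi$ of $E'$ and $\chi_E$ of $E$, trivial on the ideles of $F''$ and $F$ respectively. Then
$$\Pi={\rm Ind}_{E'}^E\,\Xi\ \boxplus\ \chi_E$$
is a tempered conjugate-orthogonal parameter for $G_1$.

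Let $C$ be the maximal compact subgroup of $\mathbf T(\A)$. We fix $\chi$ and a character of $C$ as follows. At the real places we choose them so that $\Pi_v$ is the parameter of $\sigma_1$, or of $\sigma(t)$ when $\Lambda_{v_0}(y)=y^{2it}$ for $y>0$. At the finite places $v\neq\q$ we take the trivial character of $C$. At $\q$ we require that the product is trivial on the finite group $C\cap\mathbf T(F)$, and that ${\rm Ind}\,\Xi_\q$ is irreducible. The last condition holds as soon as $\Lambda_\q^2$ is non-trivial on the infinite group of norm one elements of $F'_\q$, so both conditions can be met. We extend this character of $C$ to a character $\Lambda_0$ of $[\mathbf T]$.

The image of $\R_{>0}\subset\mathbf T(F_{v_0})$ in the compact group $[\mathbf T]/C$ is a circle. So $[\mathbf T]/C$ has a character $\Lambda_1$ with $\Lambda_{1,v_0}(z)=|z|^{2it_1}$ and $t_1>0$. We put
$$\Lambda=\Lambda_0\Lambda_1^k,\qquad \alpha=\Lambda_\p(\iota).$$
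Then $t$ and $\alpha$ have the shape stated in Theorem \ref{thm2}.

The number $\vartheta_1$ is irrational. Otherwise a positive power of $\Lambda_1$ would be trivial at $\p$. Its component at $v_0$ would then be trivial on the $\p$-units of $F'$ of relative norm one. These form a group of rank two, so their absolute values at a place above $v_0$ are dense in $\R_{>0}$. This contradicts $t_1\neq0$. In particular $\alpha\neq\pm1$ for large $k$.

We use the following facts from Rogawski's classification \cite[Chapter 13]{Ro}. The cuspidal representations that have parameter $\Pi_v$ at almost all places are tensor products of members of the local $L$-packets of $\Pi$. Such a product has multiplicity one or zero, according to a product of local signs. The packet at $\q$ has two members, and their signs are opposite. By \cite{GRS, GJR}, the product $\pi_1$ of the generic members is cuspidal and globally generic. It follows that
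\begin{equation}\label{smo}
\pi_1\text{ is the only irreducible cuspidal subspace with components }\pi_{1,v}\text{ for all }v\neq\q.
\end{equation}

The components of $\pi_1$ at $S$ are fixed. At finite $v\neq\q$ they are irreducible unramified principal series \cite{Ke}. The one at $\p$ is induced from ${\rm diag}(z,z_0,\bar z^{-1})\mapsto\alpha^{{\rm ord}(z)}$. Let $f_1\in\pi_1$ be a pure tensor of norm one that is spherical at finite $v\neq\q$, has the type of $\Phi_{1,v_0}$ at $v_0$, is the vector of Lemma \ref{lem1} at $v_1$, and is fixed at $\q$.

\subsection{The lift}\label{lift}
We fix $\Phi_{1,\q}$ and $\Phi_{3,\q}$ so that both local factors at $\q$ are positive, and we put
$$f_2=\theta(\Phi_1,f_1),\qquad \phi=\theta(\Phi_3,f_2).$$
These forms generate irreducible representations $\pi_2$ and $\pi_3$. A representation with parameter $t\neq0$ at $v_0$ has no lift to a definite space, because its infinitesimal character is not real. So $\pi_1$ does not lift to $V_2^0$, and $\pi_2$ is cuspidal by the tower property \cite{Ra, Wu}. From \eqref{norm}, \eqref{finite}, \eqref{G} and Lemma \ref{lem1} we get $\|f_2\|_2^2\asymp\mathcal G(t)$ and
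\begin{equation}\label{L2}
\|\phi\|_2\asymp\mathcal G(t)\asymp t^{n-1}e^{-\pi t}.
\end{equation}

For $v\notin S$ the vectors $f_{1,v}$ and $f_{2,v}$ are eigenvectors of $T_v$, since they span the respective eigenspaces of $K_{1,v}$ and $K_{2,v}$. This needs comment only for $f_{2,\p}$. By \eqref{finite}, lifting with $\Phi_{3,\p}$ embeds the $\tau_\p$-eigenspace of $\pi_{2,\p}$ into the space of $K_{3,\p}$-fixed vectors of $\pi_{3,\p}$, and the latter is a line.

The form $\phi$ is $K_{3,v}$-invariant for all $v\neq\q$, and its component at $\q$ is fixed. Its central character is therefore a fixed character of $C_\q/\mu_{10}$. After one more twist of $\omega_3$, by an $(n+1)$-st root of the inverse of this character, it is trivial. For large $\nu$ the form $\phi$ is then a Hecke--Maa{\ss} form on $X$. By \eqref{sph} its Laplace eigenvalue is $n^2+4t^2$. Let $\mathcal E_k$ be the joint eigenspace that contains it.

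\subsection{Multiplicity one}
We show that \eqref{smo} also holds for $\pi_2$ and $\pi_3$. We need two known results.
\begin{itemize}
\item[(i)] Let $\tilde\pi$ be an irreducible cuspidal representation of a unitary group in $m'$ variables, and let $m<m'$. Suppose that its partial standard $L$-function, twisted by a splitting character for spaces of dimension $m$, has a pole at $s=(m'-m+1)/2$. Then $\tilde\pi$ has a non-zero theta lift, with that splitting character, to some hermitian space of dimension at most $m$ and of the same parity as $m$. See \cite[Section 3]{JW} or \cite[Theorem B.4]{Liu}.
\item[(ii)] Suppose that an irreducible representation of a local unitary group in $m'$ variables lifts, with one splitting character, to two spaces in different Witt towers. Then their dimensions add up to at least $2m'+2$, see \cite{SZ}.
\end{itemize}

Let $j\in\{2,3\}$, and assume \eqref{smo} for $\pi_{j-1}$. Put $m=\dim V_{j-1}$ and $m'=\dim V_j$. Let $\tilde\pi$ be an irreducible cuspidal subspace on $G_j$ with $\tilde\pi_v\cong\pi_{j,v}$ for $v\neq\q$. By the unramified correspondence, the $L$-function in (i) is, up to finitely many Euler factors, the product of
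$$\prod_{i=1}^{m'-m}\zeta_E\Bigl(s+\frac{m'-m+1}2-i\Bigr)$$
and a unitary twist of the $L$-function of $\pi_{j-1}$ or its dual. The Euler product of the latter converges absolutely for $\Re s>1$ if $j=2$, and for $\Re s>(r-1)/2$ if $j=3$. So the pole required in (i) exists, and $\tilde\pi$ lifts to a space $W$ with $\dim W\leq m$.

By (ii), $W_v$ lies in the Witt tower of $V_{j-1,v}$ for all $v\neq\q$. By the product formula and Landherr's theorem, $W$ lies in the global Witt tower of $V_{j-1}$. It cannot be $V_{j-1}^0$, which is definite. Hence $W=V_{j-1}$, and the lift is cuspidal. By Howe duality and the hypothesis it equals $\pi_{j-1}$. By adjunction, $\tilde\pi$ is not orthogonal to $\pi_j$. This holds for every such $\tilde\pi$, so their sum is $\pi_j$.

We conclude that $\mathcal E_k$ lies in $\pi_3$ and is isomorphic to the fixed space of $K_{3,\q}$-invariants in $\pi_{3,\q}$. This proves (a).

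This finite-dimensional space is irreducible under the Hecke algebra at $\q$. By Burnside's theorem, any unit vector is carried to any other by a Hecke operator of $L^1$-norm $O(1)$. So all unit vectors in $\mathcal E_k$ have comparable sup-norms, and \emph{it suffices to prove {\rm(b)} and {\rm(c)} for the form $\phi$ of Section \ref{lift}}.

\section{Proof of Theorem \ref{thm2}(b)}\label{sec4}

\subsection{Cusps and mixed models}\label{models}
For $j=1,2$ let $M_jN_j$ be the parabolic subgroup of $G_j$ that stabilizes $Ee_j$, and let $Z_j$ be the centre of $N_j$. Let $m_j(z)$ multiply $e_j$ by $z$ and $e_j'$ by $\bar z^{-1}$. We regard $y>0$ as an idele supported at $v_0$ and write $a_j(y)=m_j(y)$. Outside a compact set, $[G_j]$ has the coordinates
$$g=\mathbf n\,a_j(y)\,b,\qquad \mathbf n\in[N_j],\quad y\gg1,\quad b\in\Omega_j.$$
Here $\Omega_j$ is the product of a bounded fundamental domain for $M_j(F)\backslash M_j(\A)^1$ and a good maximal compact subgroup. The measure is $y^{-4}\,d\mathbf n\,d^\times y\,db$ for $j=1$, and $y^{-2r}\,d\mathbf n\,d^\times y\,db$ for $j=2$. We call $y$ the \emph{height}, and we put $y=1$ on the compact part. Moving $\mathbf n$ to the right, we can represent every point as $a_j(y)b$ with $b$ in a fixed compact set.

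We realize $\omega_3$ on Schwartz functions of $x\in V_3(\A)\cong(V_3\otimes e_2')(\A)$, with values in the Weil representation of $V_3\otimes V_2^0$. We realize $\omega_1$ on Schwartz functions of $(w,\xi)\in V_2(\A)\times\A_E$, with values in the Weil representation of $u\otimes V_2^0$. Here $(w,\xi)$ stands for $e_1'\otimes w+\xi u\otimes e_2'$. Let $\theta^0$ denote the theta functional on the values. Then $\theta_\Phi$ is the sum over rational points of the terms
$$\theta_\Phi(g_3,g;x)=\theta^0\bigl((\omega_3(g_3,g)\Phi)(x)\bigr),\qquad \theta_\Phi(h,g;w,\xi)=\theta^0\bigl((\omega_1(h,g)\Phi)(w,\xi)\bigr).$$
We recall the standard formulae for these models.
\begin{itemize}
\item[(M1)] We have
\begin{align*}
(\omega_3(a_2(y))\Phi)(x)&=y^{n+1}\Phi(yx),\\
(\omega_1(a_1(y_1),a_2(y))\Phi)(w,\xi)&=y_1^{r+1}y\,\Phi(y_1a_2(y)^{-1}w,y\xi).
\end{align*}
Analogous formulae hold for $m_2(z)$, up to a unitary character.
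\item[(M2)] Left translation of $g$ by $N_2(\A)$ acts on the term $x$ through a Heisenberg operator on the value, which is trivial for $x=0$. An element $\beta\in Z_2(\A)\cong\A$ multiplies the term by $\psi(\beta\langle x,x\rangle)$.
\item[(M3)] An element $\beta\in Z_1(\A)\cong\A$ multiplies the term $(w,\xi)$ by $\psi(\beta\langle w,w\rangle)$. Now let $w=\mu e_2$ with $\mu\in E$. Then $\beta\in Z_2(\A)$ multiplies the term by $\psi(-\beta\eta\xi\bar\xi)$. An element of $N_1(\A)$ that maps $e_1'$ to $e_1'+\zeta u+*e_1$ multiplies it by $\psi_N(\zeta\mu\bar\xi)$, where
$$\psi_N(\zeta)=\psi\bigl(\pm{\rm tr}_{E/F}(\iota^{-1}\eta\zeta)\bigr)$$
with an immaterial fixed sign.
\item[(M4)] The operator $\varrho(\mathbf v)$ translates the variable by the corresponding component of $\mathbf v$, multiplies by a unitary additive character, and applies a Heisenberg operator to the value.
\end{itemize}

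The Heisenberg nilmanifold is compact. Hence the functionals $\theta^0\circ\varrho(\mathbf v^0)$ on the values are bounded by one continuous seminorm, uniformly in $\mathbf v^0$. We use this throughout.

Write $\psi_{v_0}({\rm tr}(\iota^{-1}z))=e^{\pm i\kappa\Im z}$ with $\kappa>0$. At $v_0$ the two vacua are $e^{-\kappa|x|^2/2}$ and $e^{-\kappa(|w|^2+\eta|\xi|^2)/2}$, times the vacuum in the values. The vectors $\Phi_{3,v_0}$ and $\Phi_{1,v_0}$ are obtained by multiplying them with polynomials of degree $r-1$ in $x$ and of degree $n-r+1$ in $w$, respectively.

\subsection{The Whittaker function}
Let $W_f$ be the $\psi_N$-Whittaker function of $f\in\pi_1$. The character $\psi_N$ has conductor $\mathcal O_{E,v}$ at every finite place.

\begin{lemma}\label{lem2}
Let $f\in\pi_1$ be a non-zero $K$-finite pure tensor that agrees with $f_1$ outside $S$ and is fixed at $S$. For $\gamma\in E^\times$, $y>0$ and $b\in\Omega_1$ we have
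\begin{equation}\label{Wup}
\begin{split}
W_f(m_1(\gamma)a_1(y)b)&=A(\gamma,b)\,(|\gamma|_0y)^2K_{2it}(c(b)|\gamma|_0y),\\
A(\gamma,b)&\ll\delta\,t^{-1+\eps}e^{\pi t}(1+|\gamma|_1)^{-B},
\end{split}
\end{equation}
where $c(b)\asymp1$, and $A(\gamma,b)=0$ unless $\gamma$ lies in a fixed lattice. Moreover, there is a fixed $h_0\in G_1(F_{v_1}\times F_\q)$ such that
\begin{equation}\label{Wlow}
|W_f(a_1(y)h_0)|\gg\delta\,t^{-1-\eps}e^{\pi t}\,y^2\,|K_{2it}(\kappa\sqrt{2\eta}\,y)|.
\end{equation}
\end{lemma}

\begin{proof}
We use the formula conjectured by Lapid and Mao \cite{LM}, which is proved for unitary groups in \cite{BPC, Mo}. It expresses $|W_f(h)|^2$ as a fixed constant times $L(1,\Pi,{\rm As}^-)^{-1}$ times a product of local factors. We omit from the $L$-function the places $v_0,v_1,\p,\q$. Outside these places the local factor is the squared modulus of the spherical Whittaker function, normalized to be $1$ at the identity. At these four places it is the regularized $\psi_N$-Fourier transform of the matrix coefficient of $\pi_{1,v}(h)f_v$. This is the squared modulus of a non-zero Whittaker functional. For a unitary principal series it is a fixed multiple of the squared modulus of the Jacquet integral \cite[Section 2]{LM}.

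\emph{The $L$-value.} We have
$$L(s,\Pi,{\rm As}^-)=L(s,\chi_{E/F})^2L(s,\chi_{F'/F})\,L(s,\Xi|_{F'}\cdot\chi_{E'/F'})\,L(s,\Xi\cdot\chi_E^{-1}\circ{\rm N}_{E'/E}).$$
The last two characters have bounded finite conductor. They restrict to $y^{2it}$ and $y^{-2it}$ at the two places above $v_0$, so they are not twists of real characters by powers of the norm. The classical zero-free region \cite[Chapter 5]{IK} gives $L(1,\Pi,{\rm As}^-)=t^{o(1)}$.

\emph{The place $\p$.} Let $q=5$ and $\alpha=q^{-s}$. The spherical section is $g\mapsto\|g^{-1}e_1\|^{-1-s}$, with the maximum norm. On the big cell the coordinates of $g^{-1}e_1$ are, up to sign,
$$\tfrac12\eta\zeta\bar\zeta+\iota\beta,\quad\zeta,\quad1\qquad(\zeta\in E_\p,\ \beta\in F_\p).$$
So $\|g^{-1}e_1\|=\max(1,|\zeta|_E^2,q^{-1}|\beta|_F^2)$. If $\max(1,|\zeta|_E)=q^l$, the integral over $\beta$ equals
$$q^l\Bigl(\frac\alpha q\Bigr)^{2l}+\sum_{i>l}(q^i-q^{i-1})\Bigl(\frac\alpha q\Bigr)^{2i-1}=\Bigl(\frac{\alpha^2}q\Bigr)^l\,\frac{(1+\alpha)(1-\alpha/q)}{1-\alpha^2/q}.$$
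The remaining integral over $\zeta$ is the unramified Jacquet integral of ${\rm GL}_2(E_\p)$. Thus the Jacquet integral at $m_1(\iota^l)$ vanishes for $l<0$, and for $l\geq0$ it equals
\begin{equation}\label{key}
(1+\alpha)(1-\alpha/q)\,q^{-l}\,(\alpha^l+\alpha^{l-2}+\ldots+\alpha^{-l}).
\end{equation}
This is $O(\delta)$ for all $l$, and it has modulus $\asymp\delta$ for $l=0$.

\emph{The place $v_0$.} On the big cell the section is
$$(P+i\beta)^{-1-it\mp\ell_1/2}(P-i\beta)^{-1-it\pm\ell_1/2},\qquad P=1+\tfrac12\eta|\zeta|^2,$$
after rescaling $\beta\in\R$. Its integral over $\beta$ is
$$\frac{2\pi\,\Gamma(1+2it)\,(2P)^{-1-2it}}{\Gamma(1+it+\ell_1/2)\Gamma(1+it-\ell_1/2)}.$$
We integrate this against $e^{\pm i\kappa\eta y\Im\zeta}$, using \cite[6.565.4]{GR} and analytic continuation in $t$. Up to a factor of fixed modulus that is independent of $y$, the Jacquet integral at $a_1(y)$ is
$$\frac{y^2K_{2it}(\kappa\sqrt{2\eta}\,y)}{\Gamma(1+it+\ell_1/2)\Gamma(1+it-\ell_1/2)}.$$
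The denominator has modulus $\asymp te^{-\pi t}$.

\emph{The other places.} All components are tempered. So the product of the remaining finite Whittaker functions at $m_1(\gamma)b$ is bounded, and it vanishes unless $\gamma$ lies in a fixed lattice. The function at $v_1$ is fixed and is $O((1+|\gamma|_1)^{-B})$. This proves \eqref{Wup}. For \eqref{Wlow} we choose $h_0$ so that the two fixed Whittaker functions at $S$ do not vanish there.
\end{proof}

\subsection{Lifting back}
Put $f_2'=\theta^*(\Phi_3,\phi)$ and $f_1'=\theta^*(\Phi_1,f_2')$. We apply \eqref{rallis} twice, and recall that $f_{1,v}$ and $f_{2,v}$ are eigenvectors of $T_v$ for $v\notin S$. This gives
$$f_1'=C_0f,\qquad C_0\asymp\mathcal G(t)^2,$$
with $f$ as in Lemma \ref{lem2}. Here $f\neq0$, because $\langle f_1',f_1\rangle=\|\phi\|_2^2$.

Let $J\subset G_2$ be the stabilizer of the vector $e_2$; the quotient $[J]$ is compact. By (M3) and Witt's theorem, the $\psi_N$-coefficient of $\theta_{\Phi_1}(\cdot,g)$ is the sum of $\theta_{\Phi_1}(\cdot,\gamma g;e_2,1)$ over $\gamma\in J(F)\backslash G_2(F)$. We unfold, and integrate over $[Z_2]$ using (M2) and (M3). This gives
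$$W_{f_1'}(h)=\int_{J(F)\backslash G_2(\A)}\theta_{\Phi_1}(h,g;e_2,1)\int_{[G_3]}\sum_{\langle x,x\rangle=-\eta}\overline{\theta_{\Phi_3}(g_3,g;x)}\,\phi(g_3)\,dg_3\,dg.$$
The two kernels do not depend on $k$. We take $h=a_1(Y)h_0$ with $Y\geq1$ and estimate them by their absolute values.

Write $g$ as the product of an element of $[J]$, an element $m_2(z)$ with $z\in\A_E^\times$, and an element of the maximal compact subgroup. Put $y=|z|_0$. By (M1), the first kernel confines the finite part of $z$ to a compact set, and it decays rapidly in $|z|_1+|z|_1^{-1}$. Its factor at $v_0$ is
$$\ll Y^{r+1}y\,(1+Y/y)^{n-r+1}\exp\bigl(-\tfrac\kappa2(Y^2/y^2+\eta y^2)\bigr).$$

We bound the terms of the inner integral by a seminorm of the values and unfold to the quadric $\langle x,x\rangle=-\eta$. At $v_0$ this quadric is a circle bundle over the positive part $x^+\in\C^n$. The invariant measure is $dx^+$ times the angular measure, and $|x|^2=\eta+2|x^+|^2$. Up to a fixed power of $|z|_1$, the inner integral is therefore
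\begin{align*}
&\ll\|\phi\|_\infty\,y^{n+1}\int_{\C^n}(1+y+y|x^+|)^{r-1}e^{-\kappa y^2(\eta/2+|x^+|^2)}\,dx^+\\
&\ll\|\phi\|_\infty\,y^{1-n}(1+y)^{r-1}e^{-\kappa\eta y^2/2}.
\end{align*}
Completing the square, we see that $W_{f_1'}(a_1(Y)h_0)$ is bounded by a constant times
$$\|\phi\|_\infty\,e^{-\kappa\sqrt{2\eta}\,Y}\,Y^{r+1}\int_0^\infty\frac{(1+y)^{r-1}(1+Y/y)^{n-r+1}}{y^{n+2r-1}}\,e^{-\frac\kappa2(Y/y-\sqrt{2\eta}\,y)^2}\,dy.$$
The last exponential restricts $y$ to an interval of bounded length around a point $\asymp Y^{1/2}$. Hence
$$W_{f_1'}(a_1(Y)h_0)\ll\|\phi\|_\infty\,Y^{3/2}e^{-\kappa\sqrt{2\eta}\,Y}.$$

We compare this with \eqref{Wlow} and let $Y\to\infty$ for given $k$. Since $K_{2it}(x)\sim(\pi/2x)^{1/2}e^{-x}$, the dependence on $Y$ cancels. By \eqref{L2} we obtain
$$\|\phi\|_\infty\gg\mathcal G(t)^2\,\delta\,t^{-1-\eps}e^{\pi t}\asymp\delta\,t^{n-2-\eps}\|\phi\|_2,$$
which is (b).

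\section{Proof of Theorem \ref{thm2}(c)}\label{sec5}

\subsection{A change of test function}
We modify $\Phi_1$ and $\Phi_3$ at $v_0$ only. There is a vector $\mathbf w\in V_{2,v_0}$ of length $\asymp t$, in the span of the basis vectors $0$ and $1$, with the following property. For every unit vector $\mathbf u=(u_i)_{i\in I^-}$ in the negative subspace of $V_{1,v_0}$ or $V_{3,v_0}$, we have in the Fock model
$$\varrho(\mathbf u\otimes\mathbf w)1=e^{-t^2}\exp\Bigl(t\sum_{i\in I^-}(u_iz_{i0}+\bar u_iz_{i1})\Bigr).$$
Put $p_j=e^{-t^2}t^{2j}/j!$. We expand the exponential and integrate against the probability measures on the spheres. With the root vector $R$ from Section \ref{real}, this gives
\begin{equation}\label{Psi}
\begin{split}
\Psi_{1,v_0}&:=\int_{S^3}\varrho(\mathbf u\otimes\mathbf w)\Phi_{1,v_0}\,d\mathbf u=\sum_{j\geq0}\frac{p_j}{(j+1)!}R^j\Phi_{1,v_0},\\
\Psi_{3,v_0}&:=\int_{S^1}u_1^{1-r}\varrho(\mathbf u\otimes\mathbf w)1\,d\mathbf u=t^{r-1}\sum_{j\geq0}\frac{p_j}{(j+r-1)!}R^j\Phi_{3,v_0}.
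\end{split}
\end{equation}
The derivatives in $R$ do not contribute, because no variable $z_{i1}$ with $i\in I^+$ occurs. Both series converge in the Schwartz topology. Put
$$\tilde f_2=\theta(\Psi_1,f_1)\in\pi_2,\qquad \tilde\phi=\theta(\Psi_3,\tilde f_2).$$

\begin{lemma}\label{lem3}
We have $\tilde\phi=C(t)\phi$ with $C(t)\gg t^{-n-r-3}e^{\pi t}$.
\end{lemma}

\begin{proof}
The $K_{2,v_0}$-character of $f_2$ occurs once in $\pi_{2,v_0}$, and vectors of different weights are orthogonal. Integrating by parts, we find that $\theta(R^i\Phi_3,R^jf_2)$ vanishes for $i\neq j$. For $i=j$ it equals $N_j\phi$, where $N_j=\|R^jf_2\|_2^2/\|f_2\|_2^2$.

Let $\ell=n-r$. We have
$$a_s=\exp(\tanh s\,E_{10})\,(\cosh s)^{E_{00}-E_{11}}\exp(\tanh s\,E_{01}),$$
and the adjoint of $E_{10}$ is $-R$. So for small $s$ the matrix coefficient \eqref{sph} of $f_2$ equals $(\cosh s)^{-\ell}\sum_jN_j(-\sinh^2s)^j/j!^2$. Comparing coefficients gives
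$$N_j=\frac{j!\,\Gamma(r)}{\Gamma(r+j)}\,\frac{|\Gamma(r-n/2+j+it)|^2}{|\Gamma(r-n/2+it)|^2}.$$
Therefore
$$C(t)=\frac{\Gamma(r)\,t^{r-1}}{|\Gamma(r-n/2+it)|^2}\sum_{j\geq0}p_j^2\,\frac{|\Gamma(r-n/2+j+it)|^2}{(j+1)\,\Gamma(r+j)^2}.$$
All terms are positive. For $|j-t^2|\leq t$ we have $p_j\asymp1/t$, and the last fraction is $\asymp j^{-n-1}$. Hence $C(t)\gg t^{r-1}\cdot t^{n+1-2r}e^{\pi t}\cdot t^{-2n-3}$.
\end{proof}

By Lemma \ref{lem3} and \eqref{L2} we have $\|\tilde\phi\|_2\gg t^{-r-4}$. So (c) will follow from
\begin{equation}\label{goal}
\|\tilde\phi\|_\infty\ll(\delta+t^{-1})\,t^{n-r-6+\eps}.
\end{equation}

We first record the trivial bounds. By \eqref{Psi}, $\Psi_1$ and $\Psi_3$ are averages of Heisenberg translates of fixed functions. Bounded elements of the groups turn these into translates, by vectors of length $O(t)$, of functions in a fixed bounded set. Let $g\in[G_2]$ have height $y$, and let $h\in[G_1]$ have height $y_1$. Then (M1) and (M4) give
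\begin{equation}\label{triv}
\theta_{\Psi_3}(g_3,g)\ll y^{n+1},\qquad \theta_{\Psi_1}(h,g)\ll y_1^{r+1}y\,(1+y/y_1)^2\ll y_1^{r+1}y^3.
\end{equation}
The same bounds hold for the sums of the absolute values of the terms. The factor $(1+y/y_1)^2$ comes from the $e_2$-coordinate of $w$, which is the only coordinate that can be contracted.

\subsection{The first lift in the cusp}

\begin{lemma}\label{lem4}
Let $g\in[G_2]$ have height $y$. Then $\tilde f_2(g)\ll y^3t^{r+2}$. If $t^{1/2}\leq y\leq t^{1+\eps}$, then
$$\tilde f_2(g)\ll t^\eps\bigl(\delta\,t^{r-3}y^{-2}+t^{r-6}\bigr).$$
\end{lemma}

\begin{proof}
The constant term of $f_1$ along $Z_1$ is
$$f_1^{\rm ab}(h)=\sum_{\gamma\in E^\times}W_{f_1}(m_1(\gamma)h).$$
The other Fourier coefficients along $Z_1$ are indexed by the non-zero elements of a fixed lattice in $F$. Let $D$ be the product of the left derivatives along $Z_1$ at $v_0$ and $v_1$. By \eqref{prod}, $D$ multiplies each of these coefficients by a number of modulus $\gg1$. At height $y_1$, the operator $D^B$ is $y_1^{-2B}$ times a right derivative that has bounded coefficients and order $B$ at each real place. Such a derivative of $f_1$ has $L^2$-norm $O(t^B)$. By Parseval,
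\begin{equation}\label{nonab}
\|f_1-f_1^{\rm ab}\|_{L^2(y_1\asymp Y_1)}\ll(t/Y_1^2)^B.
\end{equation}

We have $|K_{2it}(x)|\ll\min(e^{-\pi t},K_0(x))$. By \eqref{Wup} and \eqref{prod}, the function $f_1^{\rm ab}$ is therefore $O(y_1^{-B})$ for $y_1\geq t^{1+\eps}$. Together with \eqref{nonab} and \eqref{triv}, this shows that the range $y_1\geq t^{1+\eps}$ is negligible in
$$\tilde f_2(g)=\int_{[G_1]}\theta_{\Psi_1}(h,g)\overline{f_1(h)}\,dh.$$
The first claim now follows from \eqref{triv}.

Let $t^{1/2}\leq y\leq t^{1+\eps}$. We insert a smooth dyadic partition of unity $U(y_1/Y_1)$. By \eqref{triv}, the part $y_1\ll t^{3/4}$ contributes
$$\ll y^3t^{3(r+1)/4}\ll t^{r-6},$$
since $r=41$. Now let $t^{3/4}\leq Y_1\leq t^{1+\eps}$. By \eqref{nonab} we may replace $f_1$ with $f_1^{\rm ab}$.

By (M1), the $e_2'$-coordinate of $w$ is stretched by the factor $yy_1\gg t^{5/4}$. The translation in (M4) is only $O(t)$. So by \eqref{prod}, the terms $(w,\xi)$ in which this coordinate is non-zero are negligible. Of the remaining terms, only those with isotropic $w$ survive the integration over $[Z_1]$. Since $V_2^0$ is anisotropic, this means $w=\mu e_2$. By (M3), integration over $[N_1]$ pairs the term $(\mu e_2,\xi)$ with the single Whittaker term $\gamma=\mu\bar\xi$. In particular, $\mu$ and $\xi$ are non-zero elements of a fixed lattice. By the decay of the Bessel function we may assume
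$$|\mu\xi|_0\leq Q:=t^{1+\eps}/Y_1.$$

Write $g=a_2(y)b_2$ and $h=a_1(y_1)b_1$, where $b_2$ is bounded and $b_1\in\Omega_1$. By (M1) and \eqref{Wup}, the contribution of the pair $(\mu,\xi)$ is an average over $b_1$ and $\mathbf u\in S^3$ of
\begin{equation}\label{term}
y\,\overline{A(\gamma,b_1)}\,|\gamma|_0^2\int_0^\infty U(y_1/Y_1)\,y_1^{r-2}\,H(y_1)\,K_{2it}(c(b_1)|\gamma|_0y_1)\,dy_1,
\end{equation}
where
$$H(y_1)=\theta^0\Bigl(\bigl(\varrho(b_1\mathbf u\otimes b_2\mathbf w)\,\omega_1(b_1,b_2)\Phi_1\bigr)(y_1y^{-1}\mu e_2,\,y\xi)\Bigr).$$

Let $u^0$ and $u'$ be the coordinates of $b_1\mathbf u$ along $u$ and $e_1'$. Let $w'$ be the coordinate of $b_2\mathbf w$ along $e_2'$. By (M4), the function $H$ on $\R$ is the product of a unitary character and the restriction of a Schwartz function to an affine line. This Schwartz function lies in a fixed bounded set. Along the line, the $e_2'$-coordinate and the $\xi$-coordinate at $v_0$ are constant, and so are all coordinates at $v_1$. The norm $\|\widehat H\|_1$ is unchanged by modulations and by affine changes of the variable. Hence
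\begin{equation}\label{H}
\|\widehat H\|_1\ll\bigl(1+|w'u'|+|y\xi-w'u^0|_0+|\mu|_1+|\xi|_1\bigr)^{-B}.
\end{equation}
On the other hand, for $c>0$ and real $\tau$ we have \cite[6.671]{GR}
$$\int_\R K_{2it}(c|x|)e^{i\tau x}\,dx=\frac{\pi\cos(2t\,{\rm arsinh}(\tau/c))}{\sqrt{c^2+\tau^2}\,\cosh\pi t}\ll\frac{e^{-\pi t}}c.$$
By Parseval, \eqref{term} is therefore $\ll\delta\,t^{-1+\eps}\,y\,Y_1^{r-2}\,|\gamma|_0\,\|\widehat H\|_1$.

A negative subspace contains no non-zero isotropic vector. So the linear map $\mathbf u\mapsto(u^0,u')$ is invertible, uniformly in $b_1$. If $|w'|$ is less than a small multiple of $y|\xi|_0$, then $|y\xi-w'u^0|_0\gg y|\xi|_0$. Otherwise $w'(u^0,u')$ runs over a $3$-dimensional ellipsoid whose axes are all $\asymp|w'|\gg y|\xi|_0$. In both cases \eqref{H} gives
$$\int_{S^3}\|\widehat H\|_1\,d\mathbf u\ll(y|\xi|_0)^{-3}(1+|\mu|_1+|\xi|_1)^{-B}.$$
By \eqref{prod} we have $|\xi|_0^{-1}\ll|\xi|_1$, $|\mu|_0\ll Q|\xi|_1$ and $|\xi|_0\ll Q|\mu|_1$. Summing over $\mu$ and $\xi$, we obtain for the dyadic piece the bound
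$$\delta\,t^{-1+\eps}y^{-2}\,Y_1^{r-2}Q^5\ll\delta\,t^{r-3+\eps}y^{-2}.$$
There are $O(\log t)$ pieces, and the lemma follows.
\end{proof}

\subsection{The second lift}
We now estimate
$$\tilde\phi(g_3)=\int_{[G_2]}\theta_{\Psi_3}(g_3,g)\overline{\tilde f_2(g)}\,dg$$
for $g_3$ in a bounded fundamental domain of the compact quotient $[G_3]$. By \eqref{triv} and the first bound of Lemma \ref{lem4}, the range $y\leq t^{1/2}$ contributes
$$\ll t^{r+2}\,t^{(n+4-2r)/2}=t^{n/2+4}\leq t^{n-r-7}.$$

In the remaining range write $g=\mathbf n\,a_2(y)b$. The term $x=0$ contributes nothing, by (M2) and the cuspidality of $\tilde f_2$. The other terms are supported on a fixed lattice. By (M1), (M2) and (M4) they satisfy
$$\theta_{\Psi_3}(g_3,g;x)\ll y^{n+1}\int_{S^1}\bigl(1+|yx-u_1\mathbf x|_0+|x|_1\bigr)^{-B}\,d\mathbf u,$$
where $\mathbf x\in V_{3,v_0}$ has length $O(t)$ and depends only on $g_3$ and $b$.

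We integrate this over $Y\leq y\leq2Y$ with respect to $d^\times y$. In terms of the complex variable $\zeta=y/u_1$, the result is
$$\ll\frac{Y^{n+1}}{(Y|x|_0)^2}\ \sup_{Y\leq|\zeta|\leq2Y}\bigl(1+|\zeta x-\mathbf x|_0+|x|_1\bigr)^{3-B}.$$
By \eqref{prod} we have $|x|_0^{-1}\ll|x|_1$. Moreover, $|\zeta x-\mathbf x|_0$ is at least the distance from $x$ to a disc of radius $O(t/Y)$ in the complex line $\C\mathbf x$. Hence the sum over $x\neq0$ is
$$\ll Y^{n-1}(1+t/Y)^2.$$
For $Y\geq t^{1+\eps}$ it is smaller than any power of $1/Y$, again by \eqref{prod}. So that range is negligible by the first bound of Lemma \ref{lem4}.

By the second bound of Lemma \ref{lem4}, a dyadic range with $t^{1/2}\leq Y\leq t^{1+\eps}$ contributes
$$\ll t^\eps\,Y^{n-1-2r}(1+t/Y)^2\bigl(\delta\,t^{r-3}Y^{-2}+t^{r-6}\bigr)\ll(\delta+t^{-1})\,t^{n-r-6+\eps}.$$
This establishes \eqref{goal}, and Theorem \ref{thm2} is proved.

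\begin{thebibliography}{MNP}

\bibitem[BR]{BR} J. Bernstein, A. Reznikov, \emph{Analytic continuation of representations and estimates of automorphic forms}, Ann. of Math. \textbf{150} (1999).

\bibitem[BPC]{BPC} R. Beuzart-Plessis, P.-H. Chaudouard, \emph{The global Gan--Gross--Prasad conjecture for unitary groups II. From Eisenstein series to Bessel periods}, Forum Math. Pi \textbf{13} (2025).

\bibitem[Bl]{Bl} V. Blomer, \emph{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu \textbf{19} (2020).

\bibitem[BM1]{BM1} F. Brumley, S. Marshall, \emph{Lower bounds for Maass forms on semisimple groups}, Compos. Math. \textbf{156} (2020).

\bibitem[BM2]{BM2} F. Brumley, S. Marshall, \emph{Concentration properties of theta lifts on orthogonal groups}, arXiv:2309.06433.

\bibitem[Do]{Do} H. Donnelly, \emph{Exceptional sequences of eigenfunctions for hyperbolic manifolds}, Proc. Amer. Math. Soc. \textbf{135} (2007).

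\bibitem[GGP]{GGP} W. T. Gan, B. Gross, D. Prasad, \emph{Branching laws for classical groups: the non-tempered case}, Compos. Math. \textbf{156} (2020).

\bibitem[GT]{GT} W. T. Gan, S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. \textbf{29} (2016).

\bibitem[GJR]{GJR} S. Gelbart, H. Jacquet, J. Rogawski, \emph{Generic representations for the unitary group in three variables}, Israel J. Math. \textbf{126} (2001).

\bibitem[GPR]{GPR} S. Gelbart, I. Piatetski-Shapiro, S. Rallis, \emph{Explicit constructions of automorphic $L$-functions}, Lecture Notes in Math. \textbf{1254}, Springer, 1987.

\bibitem[GRS]{GRS} S. Gelbart, J. Rogawski, D. Soudry, \emph{Endoscopy, theta-liftings, and period integrals for the unitary group in three variables}, Ann. of Math. \textbf{145} (1997).

\bibitem[GR]{GR} I. S. Gradshteyn, I. M. Ryzhik, \emph{Table of integrals, series, and products}, 7th ed., Academic Press, 2007.

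\bibitem[Ho]{Ho} R. Howe, \emph{Transcending classical invariant theory}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem[JW]{JW} D. Jiang, C. Wu, \emph{On $(\chi,b)$-factors of cuspidal automorphic representations of unitary groups I}, J. Number Theory \textbf{161} (2016).

\bibitem[Ke]{Ke} D. Keys, \emph{Principal series representations of special unitary groups over local fields}, Compos. Math. \textbf{51} (1984).

\bibitem[KNS]{KNS} I. Khayutin, P. Nelson, R. Steiner, \emph{Theta functions, fourth moments of eigenforms and the sup-norm problem II}, Forum Math. Pi \textbf{12} (2024).

\bibitem[Ku]{Ku} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. \textbf{87} (1994).

\bibitem[LM]{LM} E. Lapid, Z. Mao, \emph{A conjecture on Whittaker--Fourier coefficients of cusp forms}, J. Number Theory \textbf{146} (2015).

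\bibitem[LO]{LO} E. Lapid, O. Offen, \emph{Compact unitary periods}, Compos. Math. \textbf{143} (2007).

\bibitem[Li1]{Li1} J.-S. Li, \emph{Singular unitary representations of classical groups}, Invent. Math. \textbf{97} (1989).

\bibitem[Li2]{Li2} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. \textbf{428} (1992).

\bibitem[Liu]{Liu} Y. Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. \textbf{9} (2021).

\bibitem[MNP]{MNP} S. Marshall, H. Narita, A. Pitale, \emph{Petersson norms of Borcherds theta lifts to ${\rm O}(1,8n+1)$ with applications to injectivity and sup-norm bounds}, arXiv:2404.04426.

\bibitem[Mi]{Mi} D. Mili\'cevi\'c, \emph{Large values of eigenfunctions on arithmetic hyperbolic 3-manifolds}, Geom. Funct. Anal. \textbf{21} (2011).

\bibitem[Mo]{Mo} K. Morimoto, \emph{On Ichino--Ikeda type formula of Whittaker periods for unitary groups}, arXiv:2403.19166.

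\bibitem[Pr]{Pr} T. Przebinda, \emph{The duality correspondence of infinitesimal characters}, Colloq. Math. \textbf{70} (1996).

\bibitem[Ra]{Ra} S. Rallis, \emph{On the Howe duality conjecture}, Compos. Math. \textbf{51} (1984).

\bibitem[Ro]{Ro} J. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Studies \textbf{123}, Princeton, 1990.

\bibitem[RS]{RS} Z. Rudnick, P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem[Sa]{Sa} P. Sarnak, \emph{Letter to Morawetz}, 2004.

\bibitem[Sh]{Sh} N. Shimeno, \emph{The Plancherel formula for spherical functions with a one-dimensional $K$-type on a simply connected simple Lie group of Hermitian type}, J. Funct. Anal. \textbf{121} (1994).

\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. \textbf{28} (2015).

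\bibitem[We]{We} A. Weil, \emph{Sur la formule de Siegel dans la th\'eorie des groupes classiques}, Acta Math. \textbf{113} (1965).

\bibitem[Wu]{Wu} C. Wu, \emph{Irreducibility of theta lifting for unitary groups}, J. Number Theory \textbf{133} (2013).

\end{thebibliography}

\end{document}
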